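\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\def\CC{\mathbb{C}}
\def\RR{\mathbb{R}}
\def\QQ{\mathbb{Q}}
\def\ZZ{\mathbb{Z}}
\def\PP{\mathbb{P}}
\def\GG{\mathbb{G}}
\def\OO{\mathcal{O}}
\def\MM{\mathcal{M}}
\def\VV{\mathcal{V}}
\def\WW{\mathcal{W}}
\def\TT{\mathcal{T}}
\def\Hol{\mathcal{A}}
\def\EE{\mathfrak{E}}
\def\HH{\mathsf{H}}
\def\db{\bar{\partial}}
\def\g{\gamma}
\def\vp{\varphi}
\def\ve{\varepsilon}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\ind}{ind}
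\DeclareMathOperator{\hor}{hor}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}
\title{Zero-cycles in smooth projective families over rational varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in a smooth projective family over the projective line, over any field of characteristic zero, the fibers above rational points all have the same index. Consequently, the generic fiber of a smooth projective morphism to a stably rational complex projective manifold has a zero-cycle of degree one. No positivity is assumed of the fibers. The proof constructs a version of Seidel's count of sections which is integral, algebraic over the ground field, and invertible.
\end{abstract}

\maketitle

\section{Introduction}\label{1}
Let $f:X\to\PP^1$ be a smooth projective morphism. Throughout, fibers are assumed to be geometrically connected. Over $\CC$, such a morphism has a section. This follows from the invertibility of Seidel's count of holomorphic sections \cite{Se}, proved for arbitrary fibers by McDuff \cite{Mc}; see also Pieloch \cite{Pi}. Unlike the theorems of Graber-Harris-Starr \cite{GHS} and de Jong-He-Starr \cite{dJHS}, it asks nothing of the geometry of the fibers.

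Over a non-closed field even a constant family may have no section, and the question becomes whether the arithmetic of the fiber can vary. We settle this question for the \textit{index}, the greatest common divisor of the degrees of the closed points. For $a,b\in\PP^1(\CC)$, let $\delta_{ab}\in H_*(X_a\times X_b;\ZZ)$ be the parallel transport of the class of the diagonal of $X_a$.

\begin{theorem}\label{main}
Let $k$ be a field of characteristic zero, $f:X\to\PP^1_k$ a smooth projective morphism, and $a,b\in\PP^1(k)$. Then
\[\ind(X_a)=\ind(X_b).\]
Moreover, if $k\subset\CC$, then $\delta_{ab}$ is the class of an algebraic cycle with integer coefficients defined over $k$.
\end{theorem}

Taking $k$ to be a function field, we obtain a result about complex varieties.

\begin{corollary}\label{cor}
Let $B$ be a smooth projective stably rational complex variety and $X\to B$ a smooth projective morphism. Then the generic fiber has a zero-cycle of degree one. Moreover, $H^*(X;\ZZ)\simeq H^*(B\times X_b;\ZZ)$ as graded groups, for $b\in B$.
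\end{corollary}

\noindent As far as we know, the first assertion is new already for $B=\PP^2$. The closest earlier results are cohomological. For Hamiltonian fibrations over $\PP^1$, rational splitting is due to Lalonde-McDuff-Polterovich \cite{LMP} and McDuff \cite{Mc}. Integral splitting is due to Abouzaid-McLean-Smith \cite{AMS}, with a second proof by Bai-Xu \cite{BX}. Bai-Pomerleano-Xu \cite{BPX} proved splitting with coefficients in any field over stably rational bases. These theorems give an integral homology class of $X$ which has degree one over $B$, but they do not give an algebraic cycle with this property. The usual virtual classes are algebraic, but they have denominators and so cannot detect the index.

The hypotheses cannot simply be dropped. The real conics $x^2+y^2=tz^2$ form a smooth family over $\PP^1\setminus\{0,\infty\}$ whose index varies. Corollary \ref{cor} fails over the unirational threefold of Artin-Mumford \cite{AM}, which carries a Severi-Brauer scheme with non-zero Brauer class. We do not know whether Theorem \ref{main} holds for rational points in place of zero-cycles.

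\section*{Outline of the proof}
Parallel transport identifies all the groups $H_*(X_a\times X_b;\ZZ)$ with a single ring $\HH$ of correspondences, whose unit is $\delta=\delta_{ab}$. We construct a series $\Theta\in\HH[[q]]$ with two properties.
\begin{enumerate}
\item For $a\ne b$ in $\PP^1(k)$, its coefficients are classes of $k$-cycles on $X_a\times X_b$.
\item It has a left inverse in $\HH((q))$.
\end{enumerate}
Theorem \ref{main} then follows from the Cayley-Hamilton theorem, used as in Kleiman's account of the standard conjectures \cite{Kl}.

The series $\Theta$ counts sections of $f$. We compactify the space of sections by quasimaps (see e.g.\ \cite{CKM}), that is, by maps to the affine cone over $X$ which may meet the vertex. These have no automorphisms. We perturb the equation and keep only the solutions which miss the vertex. This is similar in spirit to the way Fukaya-Ono \cite{FO} and Bai-Xu \cite{BX} discard the locus with isotropy. Our perturbations obey one rule:
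\begin{center}
the equation stays holomorphic near the points sent to the vertex.
\end{center}
An analytic version of the theorem of Grinberg-Kazhdan \cite{GK} and Drinfeld \cite{Dr} then shows that the moduli is locally the product of a manifold and a complex analytic set. Hence the boundary of the part we keep has real codimension at least two, whatever the fibers are. Since the perturbation can be taken to be algebraic to all orders, we get (1).

For (2) we follow Seidel \cite{Se} and glue $X$ to its pullback by an orientation-reversing map of the sphere. The result deforms to a constant family. We compare it with its pieces by an alternating sum over chains of spheres. Sums of this kind come from the work of Givental \cite{Gi} and Lee \cite{Lee} on quantum $K$-theory, and were used for sections of fibrations by Chow-Leung \cite[Appendix A]{CL}. Here they let us avoid all degenerations at a node: among sufficiently many necks, every solution is almost constant on at least one, and the terms in which that neck is cut and uncut cancel.

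\section{Preliminaries}\label{2}
\subsection{Notations}\label{2a}
Until Section \ref{4d} we assume $k\subset\CC$, and varieties are identified with their complex points. Let $n$ be the relative dimension of $f$. Fix an embedding $X\subset\PP^N\times\PP^1$ over $\PP^1_k$ and put
\[O:=\{0\}\times\PP^1,\qquad Z:=O\cup\{(v,t)\in\CC^{N+1}\times\PP^1\mid v\neq0,\ ([v],t)\in X\}.\]
Denote by $Z_t$ the fiber of $Z$ over $t$. For $(v,t)\in Z\setminus O$, let $\Pi_{(v,t)}$ be the orthogonal projection of $\CC^{N+1}$ onto $T_vZ_t$. A tangent vector is \textit{vertical} if its $\PP^1$-component is zero.

Since $\PP^1\times\PP^1$ is simply connected, the local system $H_*(X_a\times X_b;\ZZ)$ is constant. Its fiber $\HH$ is a finitely generated abelian group, and composition of correspondences makes it a ring with unit $\delta$.

We use pseudocycles as in \cite[Section 6.5]{MS} and \cite{Zi}. A smooth map from an oriented $m$-manifold to a closed manifold $F$ is a \textit{pseudocycle} if its limit set $\Omega$ is covered by countably many smooth images of manifolds of dimension at most $m-2$. Its class is the image of the fundamental class in $H_m^{BM}(F\setminus\Omega;\ZZ)=H_m(F;\ZZ)$. This class is compatible with bordisms, products and transverse intersections.

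\subsection{Counting zeros}\label{2b}
We recall Carleman's similarity principle \cite[Theorem 2.3.5]{MS}. Suppose a vector-valued function $v\in W^{1,4}$ on a connected Riemann surface satisfies $|\db v|\leqslant C|v|$ and is not identically zero. Then its zeros are isolated, and near each of them $v=z^mv'$, where $m\geqslant1$, $v'\in W^{1,4}$ and $v'(0)\ne0$.

Let $\omega$ be the area form of $\PP^1$.

\begin{lemma}\label{zeros}
There is a constant $C_0$ with the following property. Let $\vp:\PP^1\to\PP^1$ be smooth and let $v\not\equiv0$ be a $W^{1,4}$-section of $\OO(d)^{N+1}$. Assume that $\g=(v,\vp)$ takes values in $Z$ and that $\Pi_\g\db v=0$ where $v\ne0$. Then $|\db v|\leqslant C_0|\db\vp||v|$, and
\[\#\{v=0\}\leqslant d+C_0\int|\vp^*\omega|.\]
\end{lemma}
\begin{proof}
Let $\hor_{(v,t)}:T_t\PP^1\to\CC^{N+1}$ be the lift to $TZ$ which is orthogonal to $T_vZ_t$. It is complex linear, and homogeneous of degree one in $v$. The equation reads $\db v=\hor_\g(\db\vp)$, which gives the first claim.

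By the similarity principle, $u=[v]$ extends to a $W^{1,4}$-map to $\PP^N$, and $d$ is the sum of $\int u^*\omega_{FS}$ and the multiplicities of the zeros. The horizontal and vertical parts of $du$ take values in orthogonal complex subspaces. The vertical part is complex linear, so it contributes non-negatively to $u^*\omega_{FS}$. The horizontal part contributes a bounded multiple of $\vp^*\omega$.
\end{proof}

\subsection{Collapsing maps}\label{2c}
Identify $\PP^1$ with the unit sphere in $\RR^3$, with $0$ and $\infty$ at the poles. Choose smooth non-decreasing functions $\kappa_1,\kappa_2,\ldots$ on $[-1,1]$ such that
\begin{itemize}
\item each $\kappa_i$ fixes $-1,0,1$ and is constant near these points;
\item $|\kappa_i(x)-x|\leqslant1/10$; and
\item the supports of the $\kappa_i'$ are pairwise disjoint.
\end{itemize}
Let $K_i\subset\PP^1$ be the set of points with a coordinate in $\supp\kappa_i'$. Every point lies in at most three of the $K_i$.

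For a finitely supported probability vector $\rho=(\rho_i)$, put $\kappa=\sum\rho_i\kappa_i$, and let $c_\rho(x)$ be the unit vector in the direction of $(\kappa(x_1),\kappa(x_2),\kappa(x_3))$. For $s\in[0,1]$, let $c_{\rho,s}(x)$ be the image of $x$ under dilation by $s$ in a stereographic coordinate centered at $c_\rho(x)$. Thus $c_{\rho,0}=c_\rho$ and $c_{\rho,1}=\id$, and all these maps fix the poles.

\begin{lemma}\label{collapse}
Outside $\bigcup_{\rho_i>0}K_i$, the map $c_\rho$ is locally constant and $c_{\rho,s}$ is holomorphic. The integral $\int|c_{\rho,s}^*\omega|$ is bounded independently of $\rho$ and $s$.
\end{lemma}
\begin{proof}
The first claim is immediate. The map $c_{\rho,s}$ is a fixed smooth function of $s$, the $x_j$ and the $\kappa(x_j)$. So $c_{\rho,s}^*\omega$ is a combination, with uniformly bounded coefficients, of the forms $dx_j\wedge dx_l$, $d\kappa(x_j)\wedge dx_l$ and $d\kappa(x_j)\wedge d\kappa(x_l)$ with $j\ne l$. Since $\kappa$ is monotone, each of these has total mass at most $8$.
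\end{proof}

\subsection{Holomorphic discs in the cone}\label{2d}
Let $\g_0=(v_0,\vp_0)$ be a holomorphic germ $(\CC,0)\to Z$ such that $v_0$ has an isolated zero at $0$. We work over an affine chart of $\PP^1$ with coordinate $x_0$. Choose linear forms $x_1,\ldots,x_{n+1}$ on $\CC^{N+1}$ such that $x=(x_0,\ldots,x_{n+1})$ is \'etale on $Z$ at a general point of $\g_0$. Choose a polynomial $\Delta$ which vanishes on $O$ and wherever $x|_Z$ is not \'etale, with $\Delta(\g_0)\not\equiv0$. After replacing $\Delta$ by a power, the vector fields
\[\xi_j:=\Delta\,\partial/\partial x_j,\qquad j=0,\ldots,n+1,\]
extend to polynomial vector fields on $\CC^{N+2}$ which are tangent to $Z$, vanish on $O$, and are vertical for $j\geqslant1$.

Let $D$ be a closed disc about $0$ on which $\Delta(\g_0)$ has no other zero. Let $\Hol$ be the Banach algebra of holomorphic functions of class $W^{2,2}$ on $D$. For small $\alpha\in\Hol^{n+2}$, we write $\exp(\alpha\xi)$ for the time-one flow of $\sum\alpha_j(z)\xi_j$, applied at each $z\in D$. The following lemma is modeled on \cite{GK,Dr}.

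\begin{lemma}\label{disc}
There are a finite-dimensional ball $Q$, a closed analytic subset $0\in Y\subset Q$ and a holomorphic map $\eta\mapsto\g_\eta$ from $Q$ to $\Hol^{N+2}$ such that
\[(\eta,\alpha)\mapsto\exp(\alpha\xi)\g_\eta\]
is a homeomorphism from a neighborhood of the origin in $Y\times\Hol^{n+2}$ onto a neighborhood of $\g_0$ among the $Z$-valued elements of $\Hol^{N+2}$. The same holds for discs with $\vp=\vp_0$, if we omit $\xi_0$.
\end{lemma}
\begin{proof}
Let $e$ be the order of $\Delta(\g_0)$ at $0$. Let $\mathcal S\subset\Hol^{N+2}$ be the affine subspace on which $x(\g)-x(\g_0)$ is a vector $\eta$ of polynomials of degree less than $e$. We have $\Hol=\Delta(\g_0)\Hol\oplus\CC[z]_{<e}$. So the map $(\g,\alpha)\mapsto\exp(\alpha\xi)\g$ from $\mathcal S\times\Hol^{n+2}$ to $\Hol^{N+2}$ has invertible derivative at $(\g_0,0)$. As the flows preserve $Z$, it remains to describe the $Z$-valued elements of $\mathcal S$ near $\g_0$.

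On an annulus along $\partial D$ the map $x$ is \'etale along $\g_0$. Hence every small $\eta$ determines a unique nearby $Z$-valued map on this annulus, depending holomorphically on $\eta$. Let $Y$ be the common zero set of its negative Laurent coefficients, and let $\g_\eta$ be its non-negative part. The last assertion has the same proof.
\end{proof}

Since the $\xi_j$ vanish on $O$, the disc $\exp(\alpha\xi)\g_\eta$ misses $O$ if and only if $\g_\eta$ does. These $\eta$ form a subset $Y^\circ\subset Y$. Its complement is the image of an analytic set under a finite map, and is therefore analytic.

\section{The moduli of perturbed sections}\label{3}
\subsection{Definition of the moduli}\label{3a}
Let $\Sigma$ be a finite disjoint union of spheres, each with marked points $0,\infty$, and fix a holomorphic line bundle on $\Sigma$. A \textit{configuration} is a pair $\g=(v,\vp)$ of class $W^{2,2}$ with values in $Z$. Here $\vp:\Sigma\to\PP^1$ is a map, and $v$ is an $(N+1)$-tuple of sections with finitely many common zeros. We call $\g$ \textit{honest} if $v$ has no zeros. A torus $\GG$ acts by rescaling $v$ on each sphere.

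\begin{definition}
A \textit{family of equations}, with parameter $y$ in a finite-dimensional manifold $P$, is a system
\begin{equation}\label{eq}
\vp=\Phi(v,y),\qquad \Pi_\g\big(\db v-\nu(\g,y)\big)=0\ \text{ where }v\ne0.
\end{equation}
The maps $\Phi$ and $\nu$ are smooth on a $\GG$-invariant open set of triples $(v,\vp,y)$, not necessarily $Z$-valued. They take values in maps of class $W^{2,2}$ and in $(0,1)$-forms of class $W^{1,2}$ respectively. We require that $\Phi$ be invariant, that $\nu$ be equivariant, that their derivatives be compact operators, and that
\begin{itemize}
\item[(H)] for every solution $(\g_0,y_0)$, the zeros of $v_0$ have a neighborhood on which $\Phi(v,y)$ is holomorphic and $\nu(\g,y)=0$ for all $(\g,y)$ near $(\g_0,y_0)$.
\end{itemize}
\end{definition}

By (H), solutions near $\g_0$ are holomorphic on a fixed neighborhood of the zeros of $v_0$. Inside it, choose a disc and fields $\xi_j$ at each zero as in Section \ref{2d}. From now on $D$ is the union of these discs, and $Y^\circ\subset Y\subset Q$ are the corresponding products.

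Let $E$ be the vector bundle on $\Sigma$ which is $\g_0^*TZ$ outside the zeros (twisted by the line bundle in the $v$-direction) and has the frame $\xi_j(\g_0)$ over $D$. Let $E^{v}\subset E$ be its vertical subbundle. Define
\begin{align*}
\VV&:=\{W^{2,2}\text{-sections of }E\text{ holomorphic on }D\},\\
\WW_1&:=\{W^{2,2}\text{-sections of }\vp_0^*T\PP^1\text{ holomorphic on }D\},\\
\WW_2&:=\{E^v\text{-valued }(0,1)\text{-forms of class }W^{1,2}\text{ vanishing on }D\},
\end{align*}
and $\WW:=\WW_1\oplus\WW_2$. Linearizing \eqref{eq} gives an operator
\[L:\VV\oplus T_{y_0}P\to\WW.\]
Modulo compact operators, $L|_\VV$ is complex linear and triangular. One diagonal entry is the Cauchy-Riemann operator of $E^v$. The other is the inclusion of a closed subspace of finite codimension into $\WW_1$. Hence $L$ is Fredholm.

\begin{definition}
The family is \textit{regular} at $(\g_0,y_0)$ if $L$ is surjective for some choice of discs and fields.
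\end{definition}

At an honest solution this is ordinary transversality. The linear homotopy to a complex linear operator then orients the space of honest solutions.

\subsection{Local structure of the moduli}\label{3b}
\begin{lemma}\label{open}
Regularity is an open condition. It is preserved when the discs are shrunk and when parameters are added.
\end{lemma}
\begin{proof}
Let $\g_1$ be a solution equal or close to $\g_0$. Form $L$ at $\g_1$ using the old discs $D$ and the frames $\xi_j(\g_1)$. This operator depends continuously on $\g_1$, so it is surjective.

Now take smaller discs $D'\subset D$ about the zeros of $v_1$. We get larger spaces $\VV'\supset\VV$ and $\WW'\supset\WW$, and it suffices to show that $\VV'\to\WW'/\WW$ is surjective. This is a question on $D$, where the derivatives of $\Phi$ and $\nu$ do not contribute. Given $(w_1,w_2)\in\WW'$, take as base component $w_1$ minus a polynomial with the same jets of high order at the zeros. Then solve a $\db$-equation on $D$ for the vertical component.

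Adding parameters only enlarges the domain of $L$, once the discs are small enough.
\end{proof}

Consider a family which is regular at all its solutions. Let $\MM_m$ be the space of honest solutions of expected dimension $m$ (for fixed $y$), modulo $\GG$. It is a manifold of dimension $m+\dim P$. Evaluation at the marked points is a map $\ev$ from $\MM_m$ to a power of $X$. Take the closure of the graph of $\ev$ in the product of the space of all solutions with this power of $X$. The complement of the graph in its closure is the \textit{boundary} $\partial\MM_m$.

\begin{proposition}\label{local}$~$
\begin{enumerate}
\item Near $(\g_0,y_0)$, the solutions are parametrized by a neighborhood of the origin in $Y\times\ker L$, through the restriction of a smooth map on $Q\times\ker L$. The honest ones correspond to $Y^\circ\times\ker L$.
\item Locally, only finitely many $m$ occur. The boundary $\partial\MM_m$ is covered by countably many smooth images of manifolds of dimension at most $m+\dim P-2$.
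\item If the subfamily over a submanifold $P_1\subset P$ is also regular, then its boundary is the part of $\partial\MM_m$ lying over $P_1$.
\end{enumerate}
\end{proposition}
\begin{proof}
The configurations near $\g_0$ which are holomorphic on $D$ are parametrized by $Y\times\VV$, as follows. On $D$ use Lemma \ref{disc}. Extend the difference from $\g_0$ across $\partial D$ by a bounded linear operator, add a section of $E$ vanishing on $D$, and retract onto $Z$ away from the zeros. Then \eqref{eq} becomes a map $Y\times\VV\times P\to\WW$. The same formulas, followed by orthogonal projection to $\WW$, define a smooth map on $Q\times\VV\times P$. Its derivative in the last two variables is $L$, so (1) follows from the implicit function theorem.

Let $\widetilde A$ be the blow-up of $\CC^{N+1}\times\PP^1$ along $O$. For each marked point which is a zero of $v_0$, the value of $\g_\eta$ at that point defines a meromorphic map from $Y^\circ$ to $\widetilde A$. Let $Y^+$ be the closure of the graph of these maps. It is an analytic set, proper over $Y$, and $Y^+\setminus Y^\circ$ is a nowhere dense analytic subset. The flows $\exp(\alpha\xi)$ lift smoothly to $\widetilde A$. Therefore, before dividing by $\GG$, the closure of the graph of $\ev$ is locally $Y^+\times\ker L$. A value of $m$ corresponds to the components of $Y^+$ of a given dimension.

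Stratify the boundary of these components by complex manifolds. To divide by $\GG$, prescribe on each sphere the value of a linear functional of $v$. For general values this slice is transverse to all strata, by Sard's theorem. This proves (2).

For (3), apply the implicit function theorem using a complement to $\ker L$ inside $\VV\oplus TP_1$. The subfamily is then given by a linear subspace of $\ker L$, with the same factor $Y^+$.
\end{proof}

\subsection{The class of an equation}\label{3c}
An \textit{elementary perturbation} adds a real parameter $y$ by replacing
\[\Phi\ \text{ with }\ \exp\big(y\beta(v)h\vartheta\big)\Phi\qquad\text{or}\qquad\nu\ \text{ with }\ \nu+y\beta(v)Av.\]
Here $\vartheta$ is a holomorphic vector field on $\PP^1$, $h$ is a smooth function on $\Sigma$, and $A$ is a smooth matrix of $(0,1)$-forms. The function $\beta$ is a smooth invariant cutoff, supported where $v$ has no zero on $\supp\db h$ or $\supp A$ respectively. Condition (H) is preserved.

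Let $\EE$ be a single equation. We call it \textit{compact} if its space of solutions is compact modulo $\GG$ and the values of $\Phi$ at the marked points do not depend on $v$. At each solution, the $y$-derivatives of elementary perturbations span a dense subspace of $\WW$, and $L$ has closed image of finite codimension. So by Lemma \ref{open}, finitely many of them make a compact $\EE$ regular at all its solutions. We call the resulting family a \textit{regularization}. We always restrict it to a small neighborhood of the solutions of $\EE$, and then to a small ball of parameters. By Proposition \ref{local}(1), the space of solutions is then proper over this ball.

Call a parameter $y$ \textit{good} if the honest solutions over $y$ are transversely cut out, and the part of each $\partial\MM_m$ over $y$ is covered by manifolds of dimension at most $m-2$. By Sard's theorem, almost every $y$ is good. We compose $\ev$ with smooth retractions onto the fibers of $f$ over the values of $\Phi$ at the marked points. The honest solutions over a good $y$ then form a finite sum of pseudocycles in the product of these fibers. Denote its class by $[\EE]$.

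\begin{lemma}\label{invariance}
Every good small parameter of a regular family containing a regularization of $\EE$ gives the same class $[\EE]$, and this class does not depend on the regularization. It is multiplicative for disjoint unions of independent equations. Along a path of compact equations whose total space of solutions is compact, it varies by parallel transport.
\end{lemma}
\begin{proof}
By Proposition \ref{local}(2), a generic path between two good parameters gives a bordism of pseudocycles. Two regularizations are contained in the one which uses both sets of perturbations, and their good parameters remain good there by Proposition \ref{local}(3). A product of regularizations is a regularization. For a path, regularize it together with its two ends and take a generic path again.
\end{proof}

\subsection{Standard equations}\label{3d}
Let $\Sigma=\PP^1$, with the line bundle $\OO(d)$. Let $\sigma:\Sigma\to\PP^1$ be a smooth map which sends the marked points to poles, such that almost every point has at most two preimages. Let $s\in[0,1]$, with $s=0$ unless $\sigma=\id$. By Lemmas \ref{zeros} and \ref{collapse}, there is a constant $C_1$, independent of $d,\sigma,s$ and $\rho$, such that
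\begin{equation}\label{bound}
\vp=c_{\rho,s}\circ\sigma,\quad\Pi_\g\db v=0\quad\Longrightarrow\quad\#\{v=0\}\leqslant d+C_1.
\end{equation}
Take $R>3(d+C_1)$. Let $U_i$ be the open set of those $[v]$ with no zero on $\sigma^{-1}(K_i)$. Every $v$ in \eqref{bound} lies in $U_1\cup\cdots\cup U_R$. This union is a separable Hilbert manifold, so it has a smooth partition of unity $\rho(v)$ subordinate to the $U_i$. The \textit{standard equation} is
\[\Phi(v)=c_{\rho(v),s}\circ\sigma,\qquad\nu=0.\]
It satisfies (H) by Lemma \ref{collapse}. It has no solutions for $d<-C_1$.

\begin{lemma}\label{compact}
Standard equations are compact. Their classes do not depend on $R$ and $\rho$, and are constant along smooth paths of pairs $(\sigma,s)$ as above.
\end{lemma}
\begin{proof}
Take solutions $v_j$ with $\sup|v_j|=1$. We may assume that $\rho(v_j)$ converges. They satisfy $\db v_j=\hor_{\g_j}(\db\vp_j)$, and $\hor$ is Lipschitz. So they are bounded in $W^{2,4}$, and a subsequence converges in $C^1$. The limit $v$ satisfies \eqref{bound}, and therefore lies in the domain of $\rho$. Since $v$ has finitely many zeros, dominated convergence shows that $\db v_j$ converges in $W^{1,2}$. Hence $v_j\to v$ in $W^{2,2}$, and $v$ is a solution.

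The same argument applies to a path, with a partition of unity depending on its parameter. Two partitions of unity are joined by a line segment. Now apply Lemma \ref{invariance}.
\end{proof}

\section{Proof of the main theorem}\label{4}
\subsection{Construction of the series}\label{4a}
\begin{definition}
Let $\Theta_d\in\HH$ be the class of the equation $\Phi=\id$, $\nu=0$ in degree $d$, and put $\Theta:=\sum_{d\geqslant0}\Theta_dq^d$.
\end{definition}

The group $PGL_2(\CC)$ is connected. So by Lemma \ref{invariance}, the equation $\Phi=g$, $\nu=0$ has the same class in $\HH$ for every $g\in PGL_2(\CC)$.

\subsection{Step 1: the series is algebraic}\label{4b}
\begin{proposition}\label{algebraic}
For $a\ne b$ in $\PP^1(k)$, the class $\Theta_d\in H_*(X_a\times X_b;\ZZ)$ is represented by an integral algebraic cycle defined over $k$.
\end{proposition}

By the preceding remark we may change the coordinate over $k$ and assume $(a,b)=(0,\infty)$. Let $V=H^0(\OO(d))^{N+1}$, regarded as a space of polynomials in $z$. The solutions of $\Phi=\id$, $\nu=0$ form a cone $M\subset V\setminus\{0\}$. We first construct a special perturbation.

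For $e$ large, there are finitely many vertical polynomial vector fields on $\CC^{N+1}\times\CC$ which are defined over $k$, homogeneous of degree $e+1$ in $v$, tangent to $Z$, and span $T_vZ_t$ for $v\ne0$. Choose fields $\zeta_1,\ldots,\zeta_l$ among them, with repetitions allowed. Choose distinct points $t_1,\ldots,t_l\in\QQ^\times$ and small disjoint discs $D_i\subset\CC^\times$ about them.

For $p\in V\setminus\{0\}$, let $\chi_{i,p}$ be a cutoff which is supported in $D_i$, equals $1$ near $t_i$, and is locally constant near the zeros of $p$. We obtain it, smoothly in $[p]$, by combining $d+1$ radial cutoffs whose derivatives have disjoint supports, using a partition of unity on $\PP(V)$. Let $p(v)\in V$ be the polynomial part of $v$ at $\infty$. It is defined for all $v$ by averaging Fourier coefficients over large circles with a smooth weight. For small $w\in\CC^l$, consider
\begin{equation}\label{algeq}
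\vp=\id,\qquad\db v=\sum_i\frac{w_i\,\db\chi_{i,p(v)}}{z-t_i}\,\zeta_i(v,z).
\end{equation}
This is invariant under $(v,w)\mapsto(cv,c^{-e}w)$ for $c\in\CC^\times$.

\begin{lemma}\label{vertical}
The $t_i$ and $\zeta_i$ can be chosen so that, at every $p\in M$, the vertical part of $\VV$ and the parameters $w$ together map onto $\WW_2$.
\end{lemma}
\begin{proof}
The cokernel of $\db$ is dual to $H^0((E^v)^*\otimes K_{\PP^1})$. If $D_i$ is disjoint from $D$, the $i$-th term of \eqref{algeq} pairs with an element $\theta$ of this space to a non-zero multiple of $\langle\theta,\zeta_i\rangle(t_i)$. So finitely many pairs $(t_i,\zeta_i)$ span the cokernel at $p$. As in Lemma \ref{open}, they still do so if $p$ and the $t_i$ move slightly, and shrinking the $D_i$ has no effect. By compactness of $\PP(M)$, one finite collection works for all $p$. Finally, move the $t_i$ to make them distinct and rational.
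\end{proof}

Let $w=w_y(p(v))$, where $w_y$ runs through a finite-dimensional space of smooth sections of $\OO_{\PP(V)}(-e)^l$ which generates every fiber. Then pull the equation back by $g(z)=(z+w_0)/(1+w_\infty z)$. This gives a family $P_1$ with parameters $(y,w_0,w_\infty)$, which satisfies (H) near $M$ for small parameters. Its solutions are the $\g\circ g$, where $\g$ solves \eqref{algeq}. The evaluation map takes the values of $\g$ at $w_0$ and $1/w_\infty$.

\begin{lemma}\label{compare}
Almost every small parameter in $P_1$ gives a pseudocycle of class $\Theta_d$.
\end{lemma}
\begin{proof}
By Lemma \ref{vertical} and the last assertion of Lemma \ref{disc}, parts (1) and (2) of Proposition \ref{local} hold for $P_1$. The role of $Y$ is played by the model $Y^v$ for discs with $\vp=\id$, and the graph closure is taken over $Y^v$ and the coordinates $w_0,w_\infty$. Let $P\supset P_1$ be obtained by adding the perturbations of a regularization. By Lemma \ref{invariance}, it suffices to show that every point of $\partial\MM_m$ for $P$ which lies over $P_1$ belongs to $\partial\MM_m$ for $P_1$.

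So let honest solutions $\g_j=(v_j,\vp_j)$ of $P$ converge to a solution $\g\circ g$ of $P_1$. For large $j$, the maps $\vp_j$ are biholomorphic near the zeros of the limit. Hence the $\g_j\circ\vp_j^{-1}$ are holomorphic discs over the identity which converge to $\g$ near its zeros. They determine points $\eta_j\in Y^v$ tending to $0$.

Part (1) of Proposition \ref{local} gives solutions $\g'_j\to\g$ of \eqref{algeq} with the same $\eta_j$. They are honest. On the discs they differ from $\g_j\circ\vp_j^{-1}$ by flows which tend to the identity on $\widetilde A$. Thus the uniform distance between $\g_j'\circ\vp_j$ and $\g_j$, as maps to $X$, tends to zero. In particular $\g'_j$ and $\g_j$ are homotopic and have the same expected dimension. Choose $g_j\to g$ agreeing with $\vp_j$ at $0$ and $\infty$. Then the $\g_j'\circ g_j$ have the same limit, and the same limiting evaluation, as the $\g_j$.
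\end{proof}

\begin{proof}[Proof of Proposition \ref{algebraic}]
Given a solution of \eqref{algeq}, put
\[v_{out}=\exp\Big(-\sum_i\frac{w_i\chi_{i,p}\,\zeta_i}{z-t_i}\Big)v,\qquad v_i=\exp\Big(\frac{w_i(1-\chi_{i,p})\zeta_i}{z-t_i}\Big)v.\]
Then $v_{out}$ is holomorphic outside smaller discs about the $t_i$, the function $v_i$ is holomorphic on $D_i$, and on the overlaps
\begin{equation}\label{cech}
v_i=\exp\Big(\frac{w_i\zeta_i}{z-t_i}\Big)v_{out}.
\end{equation}
This construction is reversible.

Ignore for the moment the condition of lying in $Z$. Since $H^1(\OO(d))=0$, for each $p$ and small $w$ equation \eqref{cech} has a unique nearby solution with polynomial part $p$, and it is holomorphic in $(p,w)$. At each order in $w$, the principal parts of $v_{out}$ at the $t_i$ are determined by the lower orders. Hence its Taylor coefficients in $w$ lie in $k[p][z,(z-t_1)^{-1},\ldots,(z-t_l)^{-1}]$.

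Let $\TT$ be the set of $(p,u_0,u_\infty;w,w_0,w_\infty)$, modulo scaling, for which this solution takes values in $Z$ and its values at $w_0$ and $1/w_\infty$ lie on the lines $u_0,u_\infty\in\PP^N$. It is a closed analytic subset of a neighborhood of the zero section in the vector bundle
\[\mathsf E:=\OO(-e)^l\oplus\OO^2\longrightarrow\PP(V)\times\PP^N\times\PP^N.\]
It is defined by power series in the fiber coordinates whose coefficients are algebraic over $k$. Indeed, it suffices to impose the equations of $Z$ on $v_{out}(z)$ for rational $z$.

The locus where $v$ has a zero is also defined over $k$ to every order. By \eqref{cech}, the components of $v_{out}$ and of the $v_i$ generate the same ideals on the overlaps. They define a subspace finite over the space of $(p,w)$, which modulo any power of $(w)$ is a $k$-scheme. The locus in question is cut out by the zeroth Fitting ideal of its direct image, and Fitting ideals commute with base change.

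Let $\TT^+$ be the reduced union of the components of $\TT$ which are not contained in this locus. We treat each dimension separately. Let $\mathsf C\subset\mathsf E$ be the normal cone of $\TT^+$ along its intersection with the zero section. By GAGA, $\mathsf C$ is algebraic.

An element $\tau\in\Aut(\CC/k)$ identifies the completed local rings of $\mathsf E$ at a point of the zero section and at its conjugate. By the last two paragraphs, it matches the ideals of $\TT$ and of the locus with zeros. Minimal primes of an analytic local ring stay prime in its completion. So $\tau$ matches the ideals of $\TT^+$, and therefore those of $\mathsf C$. It follows that $\mathsf C$ is defined over $k$. The refined intersection of $[\mathsf C]$ with the zero section \cite[Chapter 6]{Fu} is then an integral cycle class over $k$. Its support maps to $X_0\times X_\infty$ by $(u_0,u_\infty)$.

By deformation to the normal cone, the homology class of this intersection is the cap product of $[\TT^+]$ with the Thom class of $\mathsf E$ \cite[Section 19.2]{Fu}. A general small parameter in $P_1$ is a smooth section of $\mathsf E$ which is close to zero and transverse to a Whitney stratification of $\TT^+$. Its intersection with the honest part of $\TT^+$ represents this cap product, and it is exactly the pseudocycle of Lemma \ref{compare}.
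\end{proof}

\subsection{Step 2: the series is invertible}\label{4c}
\begin{proposition}\label{inverse}
The series $\Theta$ has a left inverse in $\HH((q))$.
\end{proposition}
\begin{proof}
Proposition \ref{cutting} in the appendix provides $\Xi\in\HH((q))$ with $\Xi\Theta\in\delta+q\HH[[q]]$. Every element of $\delta+q\HH[[q]]$ is a unit.
\end{proof}

\subsection{Proofs of Theorem \ref{main} and Corollary \ref{cor}}\label{4d}
\begin{proof}[Proof of Theorem \ref{main}]
Assume first $k\subset\CC$ and $a\ne b$. Let $\Xi$ be a left inverse of $\Theta$. The ring $\HH((q))$ is a finite $\ZZ((q))$-algebra, so
\[\Xi^m+c_1\Xi^{m-1}+\cdots+c_m\delta=0\]
for some $c_j\in\ZZ((q))$. Multiplying by $\Theta^m$ on the right gives
\begin{equation}\label{CH}
\delta=-c_1\Theta-\cdots-c_m\Theta^m.
\end{equation}
For each $j\geqslant1$, choose points $a=a_0,a_1,\ldots,a_j=b$ of $\PP^1(k)$ with consecutive ones distinct. Composing the cycles of Proposition \ref{algebraic} along this chain shows that every coefficient of $\Theta^j$ is the class of an integral $k$-cycle on $X_a\times X_b$. The constant term of \eqref{CH} shows the same for $\delta_{ab}$.

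The $n$-dimensional part of such a cycle maps $CH_0(X_a)$ to $CH_0(X_b)$. It preserves degrees, because it induces parallel transport on $H_0$. Hence $\ind(X_b)$ divides $\ind(X_a)$, and by symmetry they are equal.

For a general $k$, the family, the points $a,b$ and a given zero-cycle on $X_a$ descend to a finitely generated subfield, which embeds into $\CC$. So $X_b$ has a zero-cycle of the same degree.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Choose a countable algebraically closed field $k_0\subset\CC$ over which $X\to B$ and $b$ are defined and $B$ is stably rational. Embed $K=k_0(B)$ into $\CC$ over $k_0$. In characteristic zero, the set of $R$-equivalence classes is a birational invariant of smooth projective varieties \cite[Proposition 10]{CTS}. It is also unchanged by taking products with projective spaces. Hence $b$ and the generic point of $B$, viewed as points of $B(K)$, are joined by a chain of morphisms $\PP^1_K\to B_K$.

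Apply Theorem \ref{main} to the pullback of $X$ along each of them. Since $X_b$ has a rational point, the generic fiber has index one. We also obtain a cycle on the product of $X_b$ with the generic fiber which induces parallel transport. Its closure in $X_b\times X$ induces an isomorphism from $H^*(X_b;\ZZ)$ to the cohomology of one fiber, and hence of every fiber. So it defines an isomorphism from the constant complex $R\Gamma(X_b,\ZZ)$ on $B$ to the derived direct image of $\ZZ_X$. The last assertion follows.
\end{proof}

\appendix
\section{A cutting formula}\label{app}
Let $\sigma^+:\PP^1\to\PP^1$ be a smooth rotation-equivariant map which sends the open unit disc homeomorphically onto $\CC$ and the rest to $\infty$. Deforming $\sigma^+$ radially to $\id$, and then $s$ to $1$, we see from Lemma \ref{compact} that its standard equations have generating series $\Theta$. Let $\Theta^-\in\HH((q))$ be the series for the map $z\mapsto\sigma^+(1/\bar z)$, and let $T\in\HH[[q]]$ be the series for the constant map $\infty$.

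\begin{proposition}\label{cutting}
For $r$ sufficiently large,
\[\sum_{l=1}^r(-1)^{l-1}\binom rl\,\Theta^-\,T^{\,l-1}\,\Theta\ \in\ \delta+q\HH[[q]].\]
\end{proposition}

We compare the coefficients of $q^d$ for a fixed $d\leqslant0$. None of the constants below depends on $d$.

\subsection{Chains of spheres}
Put $z_i=z/100^i$ for $i=1,\ldots,r+1$. On the $z$-sphere, the \textit{caps} are $\{|z|\leqslant1\}$ and $\{|z_{r+1}|\geqslant1\}$. For $1\leqslant i\leqslant r$, the $i$-th \textit{neck} is $\{1/2\leqslant|z_i|\leqslant2\}$, and its \textit{test circles} are $|z_i|=1/4$ and $|z_i|=4$. Let $\sigma$ be equal to $\sigma^+(z)$ on the first cap, to $\sigma^+(1/\bar z_{r+1})$ on the second, and to $\infty$ in between.

For $I\subset\{1,\ldots,r\}$, form $\Sigma_I$ by replacing each neck $i\in I$ with two discs: $\{|z_i|\geqslant1/2\}$ is attached to the inner side and $\{|z_i|\leqslant2\}$ to the outer side. We still call this pair the $i$-th neck, and we put $\sigma=\infty$ on it. Thus $\Sigma_I$ consists of $|I|+1$ spheres.

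A line bundle of total degree $d$ on $\Sigma_I$ is given by integers $j_i$, $i\in I$. Its sections are the functions $v$ such that $v$ is regular at the first marked point, $z^{-d}v$ is regular at the last one, and $z^{-j_i}v$ is regular at both marked points in the $i$-th neck. We always take the union over all $(j_i)$. Outside the necks, the unknown $v$ is now a function on the same domain for all $I$.

On each cap we take $\Phi=c_{\rho(v)}\circ\sigma$ as in Section \ref{3d}, with a fixed $R>3C_1$ and with $\rho$ depending only on the restriction of $v$ to that cap. Elsewhere $\Phi=\infty$.

Let $v_\ell$ denote the Fourier coefficients of $v$ on a circle $S=\{|z|=\text{const}\}$. Define
\[o(S,j):=\sum_\ell(\ell-j)^2|v_\ell|^2/|v_j|^2.\]
This measures how far the loop $v|_S$ is from a multiple of $z^j$, that is, from a fixed point of loop rotation. By Cauchy-Schwarz, $z^{-j}v$ differs on $S$ from its mean by at most $2\sqrt{o(S,j)}$ times the norm of the mean.

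Let $o_i(v)$ be the sum of $o(S,j)$ over the two test circles of the $i$-th neck. Here $j=j_i$ if $i\in I$, and we minimize over $j$ if $i\notin I$. Where $o_i<1$ the minimizer is unique, and we denote it by $j_i$ as well. The function $o_i$ is smooth there.

\subsection{Stretching a neck}
Fix a small $\ve>0$. Let $\lambda:[0,\infty]\to[0,1]$ be smooth, equal to $0$ on $[0,\ve]$ and to $1$ on $[2\ve,\infty]$. We define $\nu$ on a neck $i\notin I$ when $o_i\leqslant2\ve$, and we let it be zero in all other cases.

Put $\hat v=z^{-j_i}v$. Let $p\in Z_\infty$ be the point nearest to the mean of $\hat v$ on the inner test circle, and put $\Pi_p=\Pi_{(p,\infty)}$. For a uniform $c_0>0$, the map $\Pi_p$ is a chart from a neighborhood of $p$ in $Z_t$, for $t$ near $\infty$, onto the ball of radius $c_0|p|$ about $p$ in $T_pZ_\infty$. We restrict the equation to the open set on which $\hat v$ stays in this chart over the neck whenever $o_i\leqslant2\ve$.

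Put $x=\Pi_p\hat v$. Let $x^-$ be the Laurent series formed by the negative Fourier modes of $x$ on $|z_i|=1/2$, and $x^+$ the one formed by its positive modes on $|z_i|=2$. Let $\chi$ be a radial cutoff which is $0$ for $|z_i|\leqslant0.9$ and $1$ for $|z_i|\geqslant1.1$. We choose the vertical form $\nu$ so that, with $\lambda=\lambda(o_i)$, the equation on the neck is
\begin{equation}\label{neck}
\db x=\db\chi\cdot\big(x^+(z_i)-x^+(\lambda z_i)-x^-(z_i)+x^-(z_i/\lambda)\big).
\end{equation}
The right side is smooth in $\lambda\in[0,1]$ and vanishes for $\lambda=1$. This defines an equation $\EE_I$ on $\Sigma_I$ which satisfies (H).

Equation \eqref{neck} is equivalent to
\begin{equation}\label{glue}
x=c+(1-\chi)\big(x^-(z_i)+x^+(\lambda z_i)\big)+\chi\big(x^-(z_i/\lambda)+x^+(z_i)\big)
\end{equation}
for a constant $c$. Indeed, \eqref{neck} says that the function $c$ defined by \eqref{glue} is holomorphic. It has no negative modes on the inner boundary and no positive modes on the outer boundary, so it is then constant.

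For $\lambda>0$ we may therefore replace the neck by the longer annulus $1/2\leqslant|z_i|\leqslant2/\lambda$, carrying the holomorphic map $c+x^-(z_i)+x^+(\lambda z_i)$. For $\lambda=0$ we replace it by two discs, carrying $c+x^-$ and $c+x^+$. These maps stay in the chart by the maximum principle. Doing this at every neck turns a solution of $\EE_I$ into its \textit{stretched solution}, which lives on a chain of spheres and satisfies $\Pi_\g\db v=0$.

Suppose $o_i\leqslant3\ve$. Apply the maximum principle to the stretched solution between the test circles, and then use \eqref{glue}. We find that
\begin{equation}\label{close}
|\hat v-p|\leqslant C\sqrt\ve\,|p|\quad\text{between the test circles,}
\end{equation}
with $C$ uniform. If $i\in I$, this holds on each of the two discs with its own $p$. We fix $\ve$ so that $C\sqrt\ve$ is much smaller than $c_0$ and $1$. In particular $v$ has no zeros on such a neck.

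\begin{lemma}\label{classes}
The equation $\EE_I$ is compact. If $I\ne\emptyset$, its class is the product of the classes of the standard equations on the spheres of $\Sigma_I$. The class of $\EE_\emptyset$ is $\delta$ if $d=0$, and zero if $d<0$.
\end{lemma}
\begin{proof}
The bound \eqref{bound} applies to each sphere of a stretched solution. So only finitely many $(j_i)$ occur. Summing Lemma \ref{zeros} over these spheres shows that there are at most $C_1$ zeros in total. The proof of Lemma \ref{compact} now applies, because by \eqref{close} the term $\nu$ is bounded by a multiple of $|v|$ and limits stay inside the charts. It applies equally to the path which replaces $\lambda$ by $(1-\tau)\lambda+\tau$ for $\tau\in[0,1]$. At $\tau=1$ we have $\nu=0$, which settles the case $I\ne\emptyset$.

If $I=\emptyset$, deform the partitions of unity on the two caps linearly to a common one. This gives the standard equation for $\sigma$. Along a meridian, $\sigma$ rises from the pole $0$ to the pole $\infty$ and then returns. By lowering the maximal height, we deform it to the constant map $0$ through maps allowed in Lemma \ref{compact}. For the constant map there are no solutions if $d<0$. If $d=0$ the solutions are constant, honest and regular, and they give the diagonal.
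\end{proof}

\begin{lemma}\label{quiet}
If $r$ is large, every solution of every $\EE_I$ has $o_i<\ve$ for some $i$.
\end{lemma}
\begin{proof}
We work with the stretched solution. On a circle between the caps, the weights $|v_\ell|^2$ define a probability distribution on $\ZZ$. Let $\mu$ be its mean and $\Var$ its variance. As $v$ is holomorphic there, the derivative of $\mu$ with respect to $\log|z|$ is $2\Var$. Where a neck consists of two discs, we have $\mu\leqslant j_i$ on the inner side and $\mu\geqslant j_i$ on the outer side. So $\mu$ is non-decreasing along the whole chain.

On $|z|\leqslant4$ we have $|\db v|\leqslant C|v|$, with $C$ independent of $r$. It follows that $\sup_{|z|\leqslant3}|v|$ is at most a uniform constant times the $L^2$-norm of $v$ on $|z|=4$. Otherwise a normalized limit would be non-zero but would vanish for $1<|z|<4$, against the similarity principle. Now $\mu$ is the logarithmic derivative of the $L^2$-mean of $v$ on circles. Hence $\mu\geqslant-C_2$ on $|z|=4$, with $C_2$ independent of $r$. In the same way $\mu\leqslant d+C_2\leqslant C_2$ at the other end.

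Let $\ve'=\ve/7$ and $r>2C_2/\ve'$. For some $i$, the mean increases by less than $\ve'$ between $|z_i|=1/8$ and $|z_i|=8$. Then each of the collars $1/8\leqslant|z_i|\leqslant1/4$ and $4\leqslant|z_i|\leqslant8$ contains a circle $S$ with $\Var<\ve'$. The integer $j$ nearest to $\mu$ on $S$ satisfies $(\mu-j)^2\leqslant\Var$, so
\[o(S,j)\leqslant2\ve'/(1-2\ve')\leqslant3\ve'.\]
This $j$ is the same for the two circles, and it equals $j_i$ if the neck consists of two discs. The function $o(\,\cdot\,,j)$ is convex in $\log|z|$ on an annulus, and it decreases towards the center of a disc. Hence $o_i\leqslant6\ve'<\ve$.
\end{proof}

\subsection{Compatible perturbations}
Let $\g_0$ be a solution of $\EE_I$. Call the $i$-th neck \textit{quiet} if $o_i(v_0)\leqslant3\ve$, and let $\Sigma^\flat$ be the complement of the quiet necks. At $\g_0$ we use only elementary perturbations of the following kind.
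\begin{itemize}
\item The data $h$ and $A$ are supported in $\Sigma^\flat$.
\item The cutoff $\beta$ depends only on the restrictions of $v$ to the components of $\Sigma^\flat$, each taken up to a scalar.
\item The cutoff $\beta$ vanishes unless $o_i>2\ve$ for every neck $i$ which is not quiet for $\g_0$.
\end{itemize}
Such a perturbation makes sense for every $(I',(j_i'))$ which agrees with $(I,(j_i))$ at the necks that are not quiet. We declare it to be zero for all the others. It then has the following property: where $o_i\leqslant\ve$, it does not act on the $i$-th neck, does not depend on $v$ there, and does not depend on whether this neck is cut.

\begin{lemma}\label{compatible}
Finitely many such perturbations regularize all the $\EE_I$ at once. They can be chosen so that, at each solution, evaluation at the marked points in quiet necks maps $\ker L$ onto the corresponding product of tangent spaces of $X_\infty$.
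\end{lemma}
\begin{proof}
At $\g_0$, the allowed perturbations span a dense subspace of those elements of $\WW$ which vanish on the quiet necks. So it suffices to solve the linearized equation with an arbitrary right side on a quiet neck. We use variations supported strictly between its test circles, which change none of $\rho$, $p$ and $\lambda$. The base component is prescribed.

For the vertical component on an uncut neck, take the Cauchy transform of the remaining right side. It has no negative modes on the inner boundary and no positive modes on the outer boundary, so it does not contribute to the right side of \eqref{neck}. On a cut neck, solve the $\db$-equation on the two discs, and add constants to obtain arbitrary values at the marked points. We conclude by Lemma \ref{open} and compactness.
\end{proof}

\begin{proof}[Proof of Proposition \ref{cutting}]
Choose a family of diffeomorphisms $\psi_y$ of $X_\infty$, parametrized by a vector space, such that $\psi_0=\id$ and $y\mapsto\psi_y(x)$ is a submersion at $0$ for every $x$. Add one such parameter $y_i$ for each neck. For $i\in I$, let $\ev_i^\pm$ be the evaluations at the two marked points of the neck, retracted to $X_\infty$. Impose the matching condition
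\[\ev_i^+=\psi_{\lambda(o_i)y_i}(\ev_i^-).\]
In the charts $Y^+\times\ker L$, these conditions are transverse in the second factor. For quiet necks this follows from Lemma \ref{compatible}, and for the others from the parameters $y_i$.

Fix one general small value of all the parameters. Let $\mathcal N_I$ be the space of honest solutions on $\Sigma_I$ which satisfy the matching conditions. Evaluation at the first and last marked points makes it a sum of pseudocycles in $X_0\times X_0$. By Lemma \ref{classes}, its class is the coefficient of $q^d$ in $\Theta^-T^{|I|-1}\Theta$ if $I\ne\emptyset$, and in $\delta$ if $I=\emptyset$. It remains to show
\begin{equation}\label{cancel}
\sum_I(-1)^{|I|}[\mathcal N_I]=0.
\end{equation}

Let $i\notin I$. Formula \eqref{glue} with $\lambda=0$ identifies the closed subsets $\{o_i\leqslant\ve\}$ of $\mathcal N_I$ and $\mathcal N_{I\cup\{i\}}$. In one direction, we replace the neck by the discs $c+x^-$ and $c+x^+$. In the other, the matching condition lets us rescale one side so that $\hat v$ takes the same value at the two marked points, and we then apply \eqref{glue}. The result lies in the chart by \eqref{close}. The perturbations are unaffected, by their construction.

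These identifications commute for different $i$. They preserve the evaluation map, and they are diffeomorphisms on $\{o_i<\ve\}$. They also preserve orientations. Indeed, after solving on the neck, both linearized problems become the same boundary value problem on its complement. Up to a compact perturbation, the boundary condition is the complex linear one given by the pairs $(c+x^-,c+x^+)$.

Glue the $m$-dimensional parts of the $\mathcal N_I$ along these closed subsets. We obtain a locally compact space $\mathcal N$ of dimension at most $m$, to which each of them maps properly. By Lemma \ref{quiet}, and since the parameters are small, every point of $\mathcal N$ has a neighborhood on which $o_i<\ve$ for some $i$. There the terms $I$ and $I\cup\{i\}$ of \eqref{cancel} cancel. A Borel-Moore class of top degree vanishes if it vanishes locally. So the alternating sum is zero in $H_m^{BM}(\mathcal N;\ZZ)$. The evaluation map is proper over the complement of the union of the limit sets, and pushing forward gives \eqref{cancel}.
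\end{proof}

\begin{thebibliography}{99}
\bibitem{AMS} M. Abouzaid, M. McLean and I. Smith, \textit{Complex cobordism, Hamiltonian loops and global Kuranishi charts}, arXiv:2110.14320.
\bibitem{AM} M. Artin and D. Mumford, \textit{Some elementary examples of unirational varieties which are not rational}, Proc. London Math. Soc. 25 (1972).
\bibitem{BPX} S. Bai, D. Pomerleano and G. Xu, \textit{Cohomological splitting over rationally connected bases}, arXiv:2406.00931.
\bibitem{BX} S. Bai and G. Xu, \textit{An integral Euler cycle in normally complex orbifolds and $\ZZ$-valued Gromov-Witten type invariants}, arXiv:2201.02688.
\bibitem{CL} C. H. Chow and N. C. Leung, \textit{Quantum $K$-theory of $G/P$ and $K$-homology of affine Grassmannian}, arXiv:2201.12951.
\bibitem{CKM} I. Ciocan-Fontanine, B. Kim and D. Maulik, \textit{Stable quasimaps to GIT quotients}, J. Geom. Phys. 75 (2014).
\bibitem{CTS} J.-L. Colliot-Th\'el\`ene and J.-J. Sansuc, \textit{La $R$-\'equivalence sur les tores}, Ann. Sci. \'Ecole Norm. Sup. 10 (1977).
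\bibitem{dJHS} A. J. de Jong, X. He and J. Starr, \textit{Families of rationally simply connected varieties over surfaces and torsors for semisimple groups}, Publ. Math. IH\'ES 114 (2011).
\bibitem{Dr} V. Drinfeld, \textit{On the Grinberg-Kazhdan formal arc theorem}, arXiv:math/0203263.
\bibitem{FO} K. Fukaya and K. Ono, \textit{Floer homology and Gromov-Witten invariant over integer of general symplectic manifolds: summary}, Adv. Stud. Pure Math. 31 (2001).
\bibitem{Fu} W. Fulton, \textit{Intersection theory}, 2nd ed., Springer, 1998.
\bibitem{Gi} A. Givental, \textit{On the WDVV equation in quantum $K$-theory}, Michigan Math. J. 48 (2000).
\bibitem{GHS} T. Graber, J. Harris and J. Starr, \textit{Families of rationally connected varieties}, J. Amer. Math. Soc. 16 (2003).
\bibitem{GK} M. Grinberg and D. Kazhdan, \textit{Versal deformations of formal arcs}, Geom. Funct. Anal. 10 (2000).
\bibitem{Kl} S. Kleiman, \textit{Algebraic cycles and the Weil conjectures}, in Dix expos\'es sur la cohomologie des sch\'emas, North-Holland, 1968.
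\bibitem{LMP} F. Lalonde, D. McDuff and L. Polterovich, \textit{Topological rigidity of Hamiltonian loops and quantum homology}, Invent. Math. 135 (1999).
\bibitem{Lee} Y.-P. Lee, \textit{Quantum $K$-theory, I: Foundations}, Duke Math. J. 121 (2004).
\bibitem{Mc} D. McDuff, \textit{Quantum homology of fibrations over $S^2$}, Internat. J. Math. 11 (2000).
\bibitem{MS} D. McDuff and D. Salamon, \textit{$J$-holomorphic curves and symplectic topology}, 2nd ed., Amer. Math. Soc., 2012.
\bibitem{Pi} A. Pieloch, \textit{Sections and unirulings of families over $\PP^1$}, Geom. Funct. Anal. 34 (2024).
\bibitem{Se} P. Seidel, \textit{$\pi_1$ of symplectic automorphism groups and invertibles in quantum homology rings}, Geom. Funct. Anal. 7 (1997).
\bibitem{Zi} A. Zinger, \textit{Pseudocycles and integral homology}, Trans. Amer. Math. Soc. 360 (2008).
\end{thebibliography}

\end{document}
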